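\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{obs}[teo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\W}{\mathcal W}

\begin{document}

\title[Uniqueness and stability of traveling waves]{Uniqueness and stability of periodic and solitary waves for Intermediate Long Wave type and Kawahara equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a condition on the symbol of $\M$ under which $u_t+2uu_x-(\M u)_x=0$ has exactly one ground state, up to translation, for each period and each admissible speed, and exactly one solitary ground state for each positive speed. All these waves are nondegenerate and orbitally stable. The proof uses no formula for the profile, no integrability and no scaling symmetry. The result covers the Intermediate Long Wave equation, its two-depth version, Smith's equation and the Kawahara equation, including its waves with oscillating tails.
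\end{abstract}

\maketitle

\section{Introduction}

A traveling wave forms when dispersion offsets nonlinear steepening, and it can be observed only if it survives small disturbances. Many models for long waves have the form
\begin{equation}\label{model}
u_t+2uu_x-(\M u)_x=0,\qquad \widehat{\M u}(\xi)=\theta(\xi)\widehat u(\xi),
\end{equation}
with a real even symbol $\theta$. The stability theory begun by Benjamin \cite{Be} and Bona \cite{Bo} for the Korteweg--de Vries equation, and extended in \cite{BSS,GSS,W}, reduces the question to two hypotheses. The linearized operator must have one negative direction and no kernel other than the one due to translations, and the momentum must increase with the speed. For a general symbol, neither hypothesis can be read off from the equation.

One way to verify them is total positivity. It was developed by Albert and Bona \cite{Al1,AB} for solitary waves and by Angulo and Natali \cite{AN} for periodic waves, and in practice it requires a formula for the Fourier transform of the profile. Angulo, Cardoso and Natali \cite{ACN} applied it to the elliptic waves of the Intermediate Long Wave (ILW) equation. Even with the formula at hand, several of their inequalities are checked numerically, for particular values of the period and the depth.

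A second way uses the structure of the fractional Laplacian. For $\theta=|\xi|^\alpha$, $\alpha<2$, uniqueness and nondegeneracy of solitary waves were proved by Frank and Lenzmann \cite{FL} and by Fall and Weth \cite{FW}, and the momentum is given by scaling. A uniqueness theorem for the sum of the Laplacian and a fractional Laplacian appears in \cite{SZZ}. In the periodic case scaling is lost, and Natali, Le and Pelinovsky \cite{NLP} obtain a stability criterion whose slope condition they evaluate numerically. Uniqueness is also known for the integrable Benjamin--Ono and ILW solitary waves \cite{AT1,AlT}. For general symbols, variational methods give the stability of a set of minimizers \cite{Al2,CB}, or the stability of one wave under a nondegeneracy assumption \cite{HJ}.

The situation is similar for the Kawahara equation \cite{Ka}, where $\theta=\beta_0\xi^2+\gamma\xi^4$. The solitary wave of speed $c$ is unique when $4\gamma c\le\beta_0^2$ \cite{AT2}. Beyond this threshold the tails oscillate and many solitary waves appear \cite{BCT}. Stability is known for special speeds \cite{Al1,KM}, under a convexity assumption \cite{Le}, and in the spectral sense for constrained minimizers \cite{PS}.

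In this paper we verify both hypotheses, for every period and every speed, from an assumption on the symbol alone. We call $\theta$ \emph{admissible} if one of the following holds:
\begin{itemize}
\item[(H)] $\theta(\xi)=|\xi|H(\xi^2)$ for a concave function $H:(0,\infty)\to(0,\infty)$;
\item[(K)] $\theta(\xi)=\beta_0\xi^2+\gamma\xi^4$ with $\beta_0\ge0$ and $\gamma>0$.
\end{itemize}
The class (H) is a convex cone. It contains every $\theta$ for which $\theta(\xi)/\xi$ is positive and concave on $(0,\infty)$, and in particular
\begin{equation}\label{examples}
\xi\coth(\delta\xi)-\delta^{-1},\qquad \sqrt{1+\xi^2}-1 .
\end{equation}
For the first symbol, concavity is the classical inequality $\sinh^3x>x^3\cosh x$. For the second, $(\theta/\xi)'=1/(s+s^2)$ with $s=\sqrt{1+\xi^2}$. These are the symbols of the ILW equation and of Smith's equation for continental shelf waves \cite{Sm}. The class also contains the two-depth model of Kubota, Ko and Dobbs \cite{KKD}, whose symbol is a positive combination of two ILW symbols, and the powers $|\xi|^\alpha$ with $1\le\alpha\le3$.

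The profile of a traveling wave $u=\psi(x-ct)$ solves
\begin{equation}\label{profile}
\M\psi+c\psi=\psi^2-b .
\end{equation}
By Galilean invariance we may take periodic profiles to have mean zero. Then $b$ is the mean of $\psi^2$. For solitary waves we take $\psi\in L^2(\R)$, $b=0$ and $c>0$. The linearized operator is
$$
\LL=\M+c-2\psi .
$$

\begin{defi}
A nonzero solution of \eqref{profile} is \emph{Fourier-monotone} if $\widehat\psi$ is even, nonnegative, and nonincreasing on the positive frequencies.
\end{defi}

\begin{teo}\label{main1}
Let $\theta$ be admissible and let $L>0$. A Fourier-monotone $L$-periodic wave of speed $c$ exists if and only if $c>-\theta(2\pi/L)$. It is unique, and we denote it by $\psi_c$.
\begin{enumerate}
\item[(i)] The map $c\mapsto\psi_c$ is real-analytic and $\partial_c\widehat\psi_c\ge0$. The function $b(c)$ has positive derivative and maps onto $(0,\infty)$.
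\item[(ii)] The translates of $\psi_c$ are the only minimizers of the energy among the functions with mean zero and the same momentum.
\item[(iii)] On functions with mean zero, $\LL$ has exactly one negative eigenvalue and its kernel is spanned by $\psi_c'$.
\item[(iv)] $\psi_c$ is linearly and orbitally stable under $L$-periodic perturbations.
\end{enumerate}
\end{teo}

\begin{teo}\label{main2}
Let $\theta$ be admissible. For every $c>0$ there is exactly one Fourier-monotone solitary wave $Q_c$.
\begin{enumerate}
\item[(i)] The map $c\mapsto Q_c$ is real-analytic, $\partial_c\widehat Q_c\ge0$, and $\frac{d}{dc}\int Q_c^2>0$.
\item[(ii)] Up to translations and a constant factor, $Q_c$ is the only minimizer of $\int u(\M+c)u$ subject to $\int u^3=1$.
\item[(iii)] $\LL$ has exactly one negative eigenvalue and its kernel is spanned by $Q_c'$.
\item[(iv)] $Q_c$ is linearly and orbitally stable.
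\end{enumerate}
\end{teo}

The precise stability statements are Theorems \ref{linear} and \ref{orbital}. For the models between the Benjamin--Ono and Korteweg--de Vries equations, the waves above are also characterized by their shape. Recall that $\Phi$ is a Bernstein function if $\Phi\ge0$ and $\Phi'$ is completely monotone. A profile is \emph{single-lobe} if it is nonconstant, even, and nonincreasing on $(0,L/2)$, or on $(0,\infty)$ for a solitary wave.

\begin{teo}\label{main3}
Suppose that $\theta$ satisfies {\rm(H)} and that $\theta(\xi)=\Phi(\xi^2)$ for a Bernstein function $\Phi$. Then the single-lobe solutions of \eqref{profile} are exactly the waves $\psi_c$ and $Q_c$.
\end{teo}

Theorem \ref{main3} applies to both symbols in \eqref{examples} and to the two-depth model, since
$$
\xi\coth(\delta\xi)-\frac1\delta=\frac2\delta\sum_{j\ge1}\frac{\xi^2}{\xi^2+(j\pi/\delta)^2}.
$$

Let us explain the argument. Stability fails, or is borderline, only if there is an even function $y\ne0$, orthogonal to $\psi$, with $(\LL+\kappa)y$ a combination of $\psi$ and $1$ for some $\kappa\ge0$. Since $\LL\psi'=0$, such a function satisfies $\LL\partial_x(\LL+\kappa)y=0$. The operator $\LL\partial_x\LL$ is quadratic in $\psi$, but the profile equation makes it linear in $\psi$. Under (H), its off-diagonal Fourier entries on even functions then all have one sign. A maximum principle in frequency shows that $\widehat y$ cannot change sign, so $y$ cannot be orthogonal to $\psi$. Under (K) the same is true after a correction term is added.

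The paper is organized as follows. Section 2 fixes notation. Section 3 constructs the waves, and Section 4 contains the spectral analysis. Uniqueness is proved in Section 5. Sections 6 and 7 treat linear and orbital stability.

\section{Notation}

Replacing $\theta(\xi)$ by $\theta(k\xi)$ preserves admissibility, so we take $L=2\pi$. The two settings are treated together. The set of frequencies is $\Gamma=\Z$ or $\Gamma=\R$, and $\Gamma_+=\Gamma\cap(0,\infty)$. Integrals over $\Z$ are sums. We normalize
$$
f(x)=\int_\Gamma\widehat f(n)e^{inx}\,dn,\qquad \langle f,g\rangle=\int_\Gamma\widehat f\,\overline{\widehat g},
$$
so that $\widehat{fg}=\widehat f*\widehat g$. The argument of a function on $\Gamma$ is often written as a subscript. The energy and the momentum are
$$
E(u)=\tfrac12\langle\M u,u\rangle-\tfrac13\langle u^2,u\rangle,\qquad F(u)=\tfrac12\langle u,u\rangle .
$$
The energy space $\W$ has norm $\langle(1+\M)u,u\rangle^{1/2}$. We write $X_0$ for the space of periodic $L^2$ functions with mean zero, or for $L^2(\R)$. The compression of $\LL$ to $X_0$ is $\LL_0$.

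A positive concave function $H$ on $(0,\infty)$ is nondecreasing, and $H(s)/s$ is nonincreasing. Hence, for every admissible symbol,
\begin{equation}\label{h}
h_n:=\theta_n/n\quad\text{is positive and nondecreasing for } n>0 .
\end{equation}
In particular $\theta$ is strictly increasing on $[0,\infty)$ and $\W\subset H^{1/2}$. Also, $\theta$ is continuous, has polynomial growth, and $\theta_0=0$.

Put $a=\widehat\psi$ and $\omega_n=\theta_n+c$. Then \eqref{profile} reads
\begin{equation}\label{fourier}
a*a=\omega a+b\,e ,
\end{equation}
where $e$ is the indicator function of $\{0\}$. The last term is absent on the line.

Every $L^2$ solution is smooth. Indeed, $a*a$ is bounded, so $|a_n|\le C(1+|n|)^{-1}$ and $a\in L^{4/3}$. Then $a*a\in L^2$, and so $a\in L^1$. Induction on $k$ gives $(1+|n|)^ka\in L^1\cap L^\infty$ for all $k$. On the line $a$ is also continuous. The same properties hold for $\widehat y$ when $y\in X_0$ and $(\LL_0+\kappa)y\in\R\psi$ with $\kappa\ge0$.

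We use repeatedly that the convolution of two even, nonnegative functions on $\Gamma$ which are nonincreasing in $|n|$ is again of this kind.

\section{Existence of Periodic and Solitary Waves}

\begin{lema}\label{basic}
Let $\psi$ be Fourier-monotone. Put $c'=c+2a_1$ in the periodic case and $c'=c$ on the line. Then $a>0$ on $\Gamma_+$, and for $m\ne n$ in $\Gamma_+$,
\begin{equation}\label{ratio}
\frac{a_{m-n}-a_{m+n}}{a_{m-n}+a_{m+n}}\ge\frac{\theta_{m+n}-\theta_{m-n}}{\theta_{m+n}+\theta_{m-n}+2c'}>0 .
\end{equation}
In the periodic case, moreover,
\begin{equation}\label{bounds}
0<\omega_1\le\|a\|_1,\qquad 2a_1^2\le\omega_1\omega_2,\qquad b\le2a_1^2+\omega_1a_1 .
\end{equation}
\end{lema}

\begin{proof}
On $\Z$ we have $a_1>0$ and $\omega_na_n\ge a_1a_{n-1}$ for $n\geq2$, so all $a_n$ are positive. On $\R$, if $a>0$ on $(-R,R)$, then $a*a>0$ on $(-2R,2R)$. Hence $a>0$ everywhere.

The function $(\theta+c')a$ is nonincreasing on $\Gamma_+$. On the line it equals $a*a$. On $\Z$ it equals $(a+a_1e)*(a+a_1e)$ there. This gives \eqref{ratio}.

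Finally, $\omega_1a_1=2\sum_{n\ge1}a_na_{n+1}$. This sum is at most $a_1\|a\|_1$, and it is at least $2a_1a_2$ and at least $b-2a_1^2$. Together with $\omega_2a_2\ge a_1^2$, this proves \eqref{bounds}.
\end{proof}

We construct waves by rearrangement in frequency, as in Lenzmann and Sok \cite{LS}. Consider the problems
\begin{align}
&\min\{E(u):\ \widehat u(0)=0,\ \langle u,u\rangle=b\},&&b>0\quad(\text{periodic case}),\label{varper}\\
&\min\{\langle(\M+c)u,u\rangle:\ \langle u^2,u\rangle=1\},&&c>0\quad(\text{line}),\label{varline}
\end{align}
over real $u\in\W$.

\begin{prop}\label{exist}
Both problems have minimizers. Every minimizer of \eqref{varper} is a translate of a Fourier-monotone wave. Every minimizer of \eqref{varline} is a positive multiple of a translate of a Fourier-monotone wave of speed $c$.
\end{prop}

\begin{proof}
Let $\widehat{u^\sharp}$ be the even function whose restriction to $\Gamma_+$ is the nonincreasing rearrangement of $|\widehat u|$ on $\Gamma_+$. In the periodic case we set $\widehat{u^\sharp}(0)=0$. Then $F(u^\sharp)=F(u)$. Since $\theta$ is strictly increasing, $\langle\M u^\sharp,u^\sharp\rangle\le\langle\M u,u\rangle$, with equality only if $|\widehat u|=\widehat{u^\sharp}$.

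For an even $f\ge0$, the quantity $(f*f*f)(0)$ does not decrease under symmetric decreasing rearrangement. On $\R$ this is Riesz's inequality. On $\Z$ it is the inequality of Hardy and Littlewood, valid when $f$ is largest at $0$; see \cite[Chapter X]{HLP} for both. On $\Z$ we apply it to $f=|\widehat u|+Me$ with $M=\max|\widehat u|$. This adds $M^3+3M\langle u,u\rangle$ to both sides. In both cases we obtain
$$
\langle u^2,u\rangle\le(|\widehat u|*|\widehat u|*|\widehat u|)(0)\le\langle(u^\sharp)^2,u^\sharp\rangle .
$$

Problem \eqref{varper} has a minimizer because $\|u\|_{L^3}^3\le C\|u\|_\W\|u\|_{L^2}^2$ and $\W$ embeds compactly in $L^3$. For \eqref{varline}, take a minimizing sequence with $u_j=u_j^\sharp$. Then
$$
0\le\widehat u_j(n)\le C\min(|n|^{-1/2},|n|^{-1})\in L^{3/2}.
$$
By Helly's theorem a subsequence of $\widehat u_j$ converges almost everywhere, hence in $L^{3/2}$. The constraint passes to the limit by Young's inequality, and Fatou's lemma gives a minimizer.

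If $u$ is any minimizer, then so is $u^\sharp$, and all the inequalities above are equalities. By the Euler--Lagrange equation, $u^\sharp$ is a Fourier-monotone wave, after multiplication by a positive constant in the case \eqref{varline}. So $|\widehat u|>0$ on $\Gamma_+$ by Lemma \ref{basic}. The equality in the first cubic inequality gives $\widehat u(m)\widehat u(n)\overline{\widehat u(m+n)}>0$ for $m,n\in\Gamma_+$. Thus the phase of $\widehat u$ is linear, and $u$ is a translate of $u^\sharp$.
\end{proof}

\section{Spectral Analysis}

Throughout this section $\psi$ is a Fourier-monotone wave, and operators act on Fourier transforms. Let $A$ be convolution with $a$, let $D$ be multiplication by $n$, and put $\mathcal K=\omega-A$. Thus $\LL=\omega-2A$. By \eqref{fourier} and its derivative in $x$,
$$
\mathcal Ka=-b\,e,\qquad \LL Da=0 .
$$
Even functions on $\Gamma$, vanishing at $0$ in the periodic case, are identified with functions on $\Gamma_+$. For such a function $z$ define
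$$
(Bz)_m=\frac1m(\LL Dz)_m+2\lambda_m(\mathcal Kz)_m,\qquad m\in\Gamma_+ .
$$
Here $\lambda_m=0$ under (H). Under (K) we take $\lambda_m=1/4$, except that $\lambda_1=0$ in the periodic case. Then $Ba=0$, and
\begin{equation}\label{B}
\begin{gathered}
(Bz)_m=(1+2\lambda_m)\omega_mz_m-2\int_{\Gamma_+}N(m,n)z_n\,dn,\\
N(m,n)=\lambda_m(a_{m-n}+a_{m+n})+\frac nm(a_{m-n}-a_{m+n}).
\end{gathered}
\end{equation}
By \eqref{ratio}, $N(m,n)>0$ for $n\ne m$.

\begin{lema}\label{liouville}
Let $z$ be real and bounded on $\Gamma_+$, and continuous on $[0,\infty)$ if $\Gamma=\R$. If $Bz\le0$, then $z$ is a multiple of $a$.
\end{lema}

\begin{proof}
We have $\int_{\Gamma_+}n(a_{m-n}-a_{m+n})\,dn=\int_\Gamma na_{m-n}\,dn=m\|a\|_1$. In the periodic case $N(m,m)=(\lambda_m-1)a_{2m}\in[-\|a\|_1,0]$. Hence $\int_{n\ne m}N(m,n)\,dn\le3\|a\|_1$, and the diagonal coefficient of $B$ is at least $\omega_m$.

Choose $R\ge1$ with $\omega_R>12\|a\|_1$. Let $s$ be the maximum of $z/a$ over $m\le R$, including $m=0$ on the line. Then $f=z-sa$ satisfies $Bf\le0$, and $f\le0$ for $m\le R$. Put $M=\sup\max(f,0)$. If $f_m>0$, then $m>R$ and $\omega_mf_m\le6\|a\|_1M$. Thus $M\le M/2$, and $f\le0$ everywhere. Consequently
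\begin{equation}\label{touch}
2\int_{n\ne m}N(m,n)|f_n|\,dn\le C_m|f_m| ,
\end{equation}
with $C_m$ locally bounded.

By the choice of $s$, $f$ vanishes at some $m_0\le R$. If $m_0>0$, then \eqref{touch} gives $f\equiv0$. If $m_0=0$, we are on the line. By \eqref{h}, $\theta_{n+m}-\theta_{n-m}\ge2mh_{n-m}$ for $m<n$. So \eqref{ratio} gives $\liminf_{m\to0}N(m,n)>0$ for every $n>0$. Letting $m\to0$ in \eqref{touch} and using Fatou's lemma, we again obtain $f\equiv0$.
\end{proof}

Next we compute $B\LL_0$. The substitution $j\mapsto m+n-j$ shows that
$$
(ADA)_{mn}=\int_\Gamma a_{m-j}\,j\,a_{j-n}\,dj=\frac{m+n}2\,(a*a)_{m-n}.
$$
We expand the products and replace $a*a$ by means of \eqref{fourier}. With $\delta_{mn}$ the kernel of the identity, the result is
\begin{align*}
(\LL D\LL)_{mn}&=m(\omega_m^2+4b)\delta_{mn}-2a_{m-n}\big[m\theta_m+n\theta_n-(m+n)\theta_{m-n}\big],\\
(\mathcal K\LL)_{mn}&=(\omega_m^2+2b)\delta_{mn}-a_{m-n}\big[2\theta_m+\theta_n-2\theta_{m-n}+c\big].
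\end{align*}
In the periodic case $\LL_0y=\LL y+2(a*y)_0\,e$. Moreover $De=0$, and $(\mathcal Ke)_m=-a_m$ for $m>0$. Therefore, for some real numbers $d_m$,
\begin{equation}\label{BL}
(B\LL_0y)_m=d_my_m-2\int_{\Gamma_+}\big[K(m,n)+4\lambda_ma_ma_n\big]y_n\,dn .
\end{equation}
The term $4\lambda_ma_ma_n$ is absent on the line, and
\begin{gather*}
K(m,n)=a_{m-n}S(m,n)+a_{m+n}S(m,-n),\\
S(m,n)=\theta_m+\frac nm\theta_n-\Big(1+\frac nm\Big)\theta_{m-n}+\lambda_m\big(2\theta_m+\theta_n-2\theta_{m-n}+c\big).
\end{gather*}

\begin{lema}\label{kernel}
$K(m,n)>0$ for all $m\ne n$ in $\Gamma_+$.
\end{lema}

\begin{proof}
\emph{The case $\lambda_m=0$.} Write
$$
K(m,n)=(a_{m-n}-a_{m+n})S(m,n)+a_{m+n}\big[S(m,n)+S(m,-n)\big].
$$
By \eqref{h},
$$
mS(m,n)=m^2h_m+n^2h_n-|m^2-n^2|h_{|m-n|}>0 .
$$
It remains to show that the bracket is nonnegative. If $n>m$, then
$$
m\big[S(m,n)+S(m,-n)\big]=2m^2h_m+(n^2-m^2)(h_{n+m}-h_{n-m})>0 .
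$$
This settles the row $m=1$ in the periodic case under (K). If $n<m$, we are under (H), and
$$
m\big[S(m,n)+S(m,-n)\big]=2m^2h_m-(m^2-n^2)(h_{m+n}+h_{m-n}).
$$
By concavity, $h_{m+n}+h_{m-n}\le2H(m^2+n^2)\le2h_m(m^2+n^2)/m^2$. So the last expression is nonnegative.

\emph{The case $\lambda_m=1/4$.} Now (K) holds, and $m\ge2$ in the periodic case. We first claim that
\begin{equation}\label{cprime}
c'\le\tfrac52c_++\theta_m,\qquad c_+=\max(c,0).
\end{equation}
This is clear on the line. In the periodic case, \eqref{bounds} and $\theta_1\le\theta_2/4$ give
$$
2a_1\le\sqrt{2\omega_1\omega_2}\le\tfrac34(\omega_1+\omega_2)\le\tfrac32c+\theta_2 ,
$$
which proves \eqref{cprime}.

Fix $m$, and divide $\theta$, $c$ and $c'$ by $\gamma m^4$. Put $\beta=\beta_0/(\gamma m^2)$, $t=n/m$ and $r=t^2$, so that $\theta_n=\beta r+r^2$. Expanding, we find
$$
S(m,\pm n)=S_0\pm(2\beta+5)t,\qquad S_0=\tfrac14c+\tfrac34\beta r-5r+\tfrac{11}4r^2 .
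$$
By \eqref{ratio} and \eqref{cprime},
$$
\frac{a_{m-n}-a_{m+n}}{a_{m-n}+a_{m+n}}\ge\frac{t(2\beta+4+4r)}{P},\qquad P=\tfrac52c_++2+6r+r^2+\beta(2+r).
$$
It therefore suffices to prove that
$$
J:=S_0P+r(2\beta+5)(2\beta+4+4r)>0 .
$$

If $c\ge0$, put $S_1=\frac14c-5r+\frac{11}4r^2$. If $c<0$, we are in the periodic case and $c>-\theta_n$; then put $S_1=-5r+\frac52r^2$. In both cases $S_0\ge S_1\ge-5r$. Since $S_1(2+r)+r(18+8r)\ge0$, the terms containing $\beta$ can be dropped:
$$
J\ge S_1\big(\tfrac52c_++2+6r+r^2\big)+20r(1+r).
$$
For $c<0$ the right side is $r(10-5r+10r^2+\frac52r^3)>0$. For $c\ge0$ it is
$$
\tfrac58c^2-\big(11t^2-\tfrac{57}8t^4-\tfrac12\big)c+t^2\big(10-\tfrac92r+\tfrac{23}2r^2+\tfrac{11}4r^3\big).
$$
The last parenthesis exceeds $9.5$. The function $11t-\frac{57}8t^3$ is less than $5.3$ for all $t>0$, and less than $4$ for $t\ge1$. So the first parenthesis is at most $4.8\,t$. Hence $J\ge\frac58c^2-4.8\,ct+9.5\,t^2$, which is positive because $4.8^2<23.75$.
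\end{proof}

The two lemmas combine to give the main step.

\begin{prop}\label{sign}
Let $\kappa\ge0$, and let $y\in X_0$ be real and even with $(\LL_0+\kappa)y\in\R\psi$. Then $\widehat y$ does not change sign.
\end{prop}

\begin{proof}
Write $y_n$ for $\widehat y(n)$, and let $|y|$ denote the function $n\mapsto|y_n|$. Put $Z=B(\LL_0+\kappa)$. By \eqref{B}, \eqref{BL} and Lemma \ref{kernel},
$$
(Zf)_m=\tilde d_mf_m-\int_{n\ne m}k(m,n)f_n\,dn,\qquad k(m,n)>0 .
$$
Since $Ba=0$, we have $Zy=0$. Multiplying by the sign of $y_m$ gives
$$
\tilde d_m|y_m|\le\int_{n\ne m}k(m,n)|y_n|\,dn,
$$
that is, $Z|y|\le0$. If $\widehat y$ takes both signs, the inequality is strict for every $m$ with $y_m\neq0$. On the other hand, $z=(\LL_0+\kappa)|y|$ satisfies the hypotheses of Lemma \ref{liouville}. Hence $z$ is a multiple of $a$ and $Z|y|=Bz=0$. So $\widehat y$ cannot take both signs.
\end{proof}

\begin{teo}\label{spectral}
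Let $\psi$ be a Fourier-monotone wave for an admissible symbol.
\begin{enumerate}
\item[(i)] There is $\nu>0$ such that $\langle\LL f,f\rangle\ge\nu\|f\|_\W^2$ for all $f\in\W\cap X_0$ orthogonal to $\psi$ and $\psi'$.
\item[(ii)] $\LL_0$ has exactly one negative eigenvalue, and its kernel is spanned by $\psi'$.
\item[(iii)] The even solution $v\in X_0$ of $\LL_0v=-\psi$ satisfies $\widehat v\ge0$ and $\langle v,\psi\rangle>0$.
\end{enumerate}
\end{teo}

\begin{proof}
The essential spectrum of $\LL_0$ is empty in the periodic case and is $[c,\infty)$ on the line. Even and odd functions can be treated separately.

For odd $f$ write $\widehat f(n)=ina_ng_n$. From $\LL Da=0$ we obtain
$$
\langle\LL f,f\rangle=2\iint_{\Gamma_+\times\Gamma_+}(a_{m-n}-a_{m+n})\,ma_m\,na_n\,|g_m-g_n|^2\,dm\,dn .
$$
By \eqref{ratio}, $\LL$ is nonnegative on odd functions, and its kernel there is spanned by $\psi'$.

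Let $-\kappa$ be the infimum of $\langle\LL y,y\rangle$ over even $y\in X_0$ with $\langle y,y\rangle=1$ and $\langle y,\psi\rangle=0$. If $\kappa\ge0$, the infimum is attained, and a real minimizer satisfies $(\LL_0+\kappa)y\in\R\psi$. By Proposition \ref{sign}, $\widehat y$ has one sign. This contradicts $\langle y,\psi\rangle=0$, since $a>0$. So $\kappa<0$. This proves (i) with the $L^2$ norm, and hence with the norm of $\W$, because $\psi$ is bounded.

We have $\langle\LL\psi,\psi\rangle=-\langle\psi^2,\psi\rangle<0$. So $\LL_0$ has exactly one negative eigenvalue. If $y$ is real and even and $\LL_0y=0$, then $\widehat y$ has one sign and $0=\langle y,\LL\psi\rangle=-\langle y,\psi^2\rangle$. Hence $y=0$. This proves (ii).

By Proposition \ref{sign}, $\widehat v$ has one sign, so $\langle v,\psi\rangle\ne0$. The even part of $X_0$ is thus the sum of $\R v$ and the orthogonal complement of $\psi$. These two subspaces are orthogonal for the form of $\LL$, and the form is positive on the second. Since there is a negative direction, $-\langle v,\psi\rangle=\langle\LL v,v\rangle<0$. This proves (iii).
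\end{proof}

\section{Uniqueness of the Waves}

We begin with the periodic case. The first lemma shows that the class of waves is preserved under small perturbations.

\begin{lema}\label{open}
Let $(a,c)$ be a Fourier-monotone periodic wave. Every real, even, mean-zero solution $(\tilde a,\tilde c)$ of \eqref{fourier} that is close enough to $(a,c)$ in $\ell^1\times\R$ is Fourier-monotone.
\end{lema}

\begin{proof}
Put $\rho=\|a\|_1+1$ and fix $R\in\mathbb N$ with $\omega_{R+1}>10\rho$. By \eqref{ratio} and its proof, $a$ is strictly decreasing on $\Gamma_+$. So we may assume that $\tilde a_1>\dots>\tilde a_{R+1}>0$. Redefine $\tilde a_0=\tilde a_1$. Then
$$
\tilde a_n=\frac{(\tilde a*\tilde a)_n}{\theta_n+\tilde c+2\tilde a_1},\qquad |n|>R .
$$
Keep the entries with $|n|\le R$ fixed, and regard this as a fixed point equation for the tail. It is a contraction of the ball of radius $\rho$ in $\ell^1$, and the tail of $\tilde a$ is its fixed point.

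Start the iteration from the zero tail. The iterates are nonnegative and increase to $\tilde a$. By induction each of them is nonincreasing in $|n|$. For $n>R$ this follows from the property of convolutions. At the junction it holds because the entry with index $R+1$ is at most $\tilde a_{R+1}<\tilde a_R$. So $\tilde a$ is nonnegative and nonincreasing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}, except (iv)]
We work with even mean-zero sequences such that $\theta a\in\ell^1$. Let a Fourier-monotone wave of speed $c_0$ be given. By \eqref{bounds}, $c_0>-\theta_1$. By Theorem \ref{spectral}, the implicit function theorem and Lemma \ref{open}, the wave lies on a unique local analytic curve $c\mapsto\psi_c$ of Fourier-monotone waves. Differentiating \eqref{profile} gives $\LL_0\partial_c\psi_c=-\psi_c$. Hence
$$
\partial_c\widehat\psi_c\ge0,\qquad b'(c)=2\langle\partial_c\psi_c,\psi_c\rangle>0 .
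$$

Extend the curve to a maximal interval $(c_1,c_0]$. As $c\downarrow c_1$ the Fourier coefficients decrease, so $\psi_c$ converges by dominated convergence. If $c_1>-\theta_1$, the limit is nonzero by the first inequality in \eqref{bounds}. It is then a Fourier-monotone wave, and the curve extends further. Therefore $c_1=-\theta_1$. The second inequality in \eqref{bounds} now shows that $\psi_c\to0$ as $c\downarrow-\theta_1$.

By the Crandall--Rabinowitz theorem \cite{CR}, the nonzero even solutions near $(0,-\theta_1)$ form a single analytic curve. We parametrize it by $a_1=\varepsilon$. The equations for $n=2$ and $n=1$ give
$$
a_2=\frac{\varepsilon^2}{\theta_2-\theta_1}+O(\varepsilon^3),\qquad c=-\theta_1+\frac{2\varepsilon^2}{\theta_2-\theta_1}+O(\varepsilon^3).
$$
So for each $c$ slightly above $-\theta_1$ there is only one small solution with $a_1>0$. Any two curves of Fourier-monotone waves thus agree near $-\theta_1$. By local uniqueness they agree wherever both are defined.

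It follows that all Fourier-monotone waves lie on one curve, defined on an interval $(-\theta_1,c^*)$. By Proposition \ref{exist}, $b(c)$ takes every positive value. By \eqref{bounds}, $b$ is bounded when $c$ is bounded. Hence $c^*=\infty$, which proves (i). Part (ii) follows from Proposition \ref{exist} and the strict monotonicity of $b$. Part (iii) is Theorem \ref{spectral}(ii).
\end{proof}

For solitary waves we show that each Fourier-monotone wave is a limit of periodic ones. The approximation uses a normalized iteration of Petviashvili type; compare \cite{PSt}.

\begin{proof}[Proof of Theorem \ref{main2}, except (iv)]
Existence is Proposition \ref{exist}, and (iii) is Theorem \ref{spectral}(ii). Let $a$ be the Fourier transform of a Fourier-monotone solitary wave of speed $c$. Let $Y$ be the space of real even functions in $L^2(\R)$. Let $\mathcal C\subset Y$ be the closed convex cone of nonnegative functions that are nonincreasing in $|n|$. Since $G=1/\omega\in L^2$, the quadratic map $\Psi(f)=G\cdot(f*f)$ is bounded on $Y$. It preserves $\mathcal C$, and $\Psi(a)=a$.

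\emph{Step 1: a local contraction.} The derivative $T=\Psi'(a)=2GA$ is Hilbert--Schmidt and satisfies $Ta=2a$. It is symmetric for the form $\int\omega fg$, so its eigenvalues are real. Put $\ell(f)=\int\omega af\big/\int\omega a^2$, so that $\ell\circ T=2\ell$.

If $Ty=\mu y$ with $y\ne0$, then $|\mu|\,\ell(|y|)\le\ell(T|y|)=2\ell(|y|)$. So $|\mu|\le2$. If in addition $\ell(y)=0$ and $\mu\ge1$, then $\LL\le0$ on the span of $a$ and $y$. This plane contains a nonzero vector orthogonal to $a$, contrary to Theorem \ref{spectral}(i). So the spectrum of $T$ on $\ker\ell$ lies in $[-2,1)$.

Now consider
$$
\mathcal T(f)=\frac12\Big(f+\frac{\Psi(f)}{\ell(\Psi(f))}\Big).
$$
Its derivative at $a$ equals $\frac12$ on $\R a$ and $\frac12(1+T)$ on $\ker\ell$. The spectral radius is less than one. Hence $\mathcal T$ is a contraction near $a$ for an equivalent norm.

Let $\tilde\Psi$ be a quadratic map on $Y$ that preserves $\mathcal C$. Suppose that its norm is bounded by a fixed constant and that $\tilde\Psi'(a)$ is close to $T$ in operator norm. Then $\tilde\Psi(a)=\frac12\tilde\Psi'(a)a$ is close to $a$, and the corresponding map $\tilde{\mathcal T}$ is a contraction of a small ball around $a$. Its iterates starting from $a$ stay in $\mathcal C$. If $f$ is their limit, then $f/\ell(\tilde\Psi(f))$ is a fixed point of $\tilde\Psi$ in $\mathcal C$. This fixed point tends to $a$ as $\tilde\Psi'(a)\to T$.

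\emph{Step 2: periodic approximation.} For $\varepsilon>0$ let $[n]$ be the point of $\varepsilon\Z$ nearest to $n$. Let $\Pi$ be averaging over the intervals on which $[\,\cdot\,]$ is constant. Define
$$
\Psi_\varepsilon(f)(n)=G([n])\,(\Pi f*\Pi f)([n]).
$$
These maps preserve $\mathcal C$ and are uniformly bounded. The operator $\Psi_\varepsilon'(a)$ has kernel $2G([m])(\Pi a)([m]-n)$. As $\varepsilon\to0$, this converges in $L^2(\R^2)$ to the kernel $2G(m)a(m-n)$ of $T$. By Step 1, $\Psi_\varepsilon$ has a fixed point $a^\varepsilon\in\mathcal C$, and $a^\varepsilon\to a$.

The function $\phi(x)=\sum_j\varepsilon a^\varepsilon(j\varepsilon)e^{ij\varepsilon x}$ has period $2\pi/\varepsilon$ and solves $\M\phi+c\phi=\phi^2$. Its mean $\phi_0=\varepsilon a^\varepsilon(0)$ is positive and $O(\sqrt\varepsilon)$. So for small $\varepsilon$, the function $\phi-\phi_0$ is a Fourier-monotone periodic wave, with speed $s=c-2\phi_0>0$ and $b=\phi_0(c-\phi_0)>0$. In particular
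$$
s^2+4b(s)=c^2 .
$$
By Theorem \ref{main1}(i), the left side is strictly increasing for $s>0$. Thus $s$, and with it $\phi$ and $a^\varepsilon$, are determined by $c$ and $\varepsilon$ alone. Letting $\varepsilon\to0$, we see that $a$ is determined by $c$. This proves uniqueness, and (ii) follows from Proposition \ref{exist}.

\emph{Step 3: dependence on $c$.} Since $1-T$ is invertible, the implicit function theorem gives an analytic curve of solutions for speeds near $c$. Step 1, applied to the maps $\Psi$ for these speeds, shows that the solutions lie in $\mathcal C$. So the curve is $c\mapsto Q_c$, and (i) follows from Theorem \ref{spectral}(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $\psi$ be a single-lobe solution. Put $\varsigma=\sqrt{c^2+4b}>0$ and $\phi=\psi+(\varsigma-c)/2$. Then $(\M+\varsigma)\phi=\phi^2$. The function $1/(\Phi+\varsigma)$ is completely monotone \cite{SSV} and tends to zero at infinity. Hence, for a finite positive measure $\sigma$ on $(0,\infty)$,
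\begin{equation}\label{subord}
\phi=\int e^{t\partial_x^2}\phi^2\,d\sigma(t)>0 .
\end{equation}

In the periodic case put $I=(0,\pi)$, $z=\cos x$ and $\varrho=\sin x$. On the line put $I=(0,\infty)$, $z=-x^2/2$ and $\varrho=x$. Smooth even functions of $x$ are smooth functions of $z$. For $k\ge1$ a direct computation gives
$$
\varrho^k\partial_z^k\,\partial_x^2=-H_k\,\varrho^k\partial_z^k,\qquad H_k=-\partial_x^2+\frac{k(k-1)}{\varrho^2}.
$$
We give $H_k$ Dirichlet conditions on $I$ and put $\mathcal G_k=\int e^{-tH_k}d\sigma(t)$. These operators are symmetric and positivity improving. If $k\ge2$ and $f>0$, then $\mathcal G_kf<\mathcal G_1f$.

Let $g_k=\varrho^k\partial_z^k\phi\in L^2(I)$. By \eqref{subord} and the Leibniz rule,
$$
g_k=\mathcal G_k\Big(2\phi g_k+\sum_{0<j<k}\binom kjg_jg_{k-j}\Big).
$$
Since $g_1=-\phi'\ge0$, we have $g_1=\mathcal G_1(2\phi g_1)>0$. Suppose that $g_1,\dots,g_{k-1}\ge0$. Then the negative part of $g_k$ satisfies $g_k^-\le\mathcal G_k(2\phi g_k^-)$. If $g_k^-\ne0$, it follows that
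$$
\int_I2\phi g_1g_k^-\le\int_I2\phi g_k^-\,\mathcal G_k(2\phi g_1)<\int_I2\phi g_k^-g_1 ,
$$
which is absurd. Hence all the $z$-derivatives of $\phi$ are nonnegative.

We now apply Bernstein's theorems on absolutely and completely monotone functions. In the periodic case, $\phi$ is a nonnegative combination of the functions $(1+\cos x)^j$, whose Fourier coefficients are $2^{-j}\binom{2j}{j+n}$. On the line, $\phi$ is a positive mixture of centered Gaussians. In both cases $\psi$ is Fourier-monotone, so it is one of the waves $\psi_c$ or $Q_c$.

Conversely, $\M$ is a positive combination of $-\partial_x^2$ and the operators $1-e^{t\partial_x^2}$, whose heat kernels are symmetric decreasing. By the rearrangement inequalities of Riesz on the line and of Baernstein and Taylor \cite{BT} on the circle, symmetric decreasing rearrangement in $x$ does not increase $\langle\M u,u\rangle$. On the line we use here that $Q_c>0$, by \eqref{subord}. By part (ii) of Theorems \ref{main1} and \ref{main2}, the rearrangement of $\psi_c$ or $Q_c$ is a translate of the same wave. The wave attains its maximum only at $x=0$, so it equals its rearrangement.
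\end{proof}

\section{Linear Stability}

From now on $\psi$ is any of the waves $\psi_c$ or $Q_c$. In the moving frame, the linearization of \eqref{model} at $\psi$ is $v_t=\partial_x\LL v$.

\begin{teo}\label{linear}
Every eigenvalue of $\partial_x\LL$, on $L^2$ functions with the period of $\psi$ or on $L^2(\R)$, is purely imaginary.
\end{teo}

\begin{proof}
Let $\partial_x\LL y=\mu y$ with $\operatorname{Re}\mu\ne0$. Then $y$ is smooth and $y\in X_0$. Moreover $\mu\langle y,\psi\rangle=-\langle y,\LL\psi'\rangle=0$. The number $\mu\langle y,\LL y\rangle=\langle\partial_x\LL y,\LL y\rangle$ is purely imaginary, while $\langle y,\LL y\rangle$ is real. So $\langle y,\LL y\rangle=0$. By Theorem \ref{spectral}(i), $y$ is a multiple of $\psi'$. Then $\mu y=0$, and $y=0$.
\end{proof}

\section{Orbital Stability}

For $u\in\W$ put $d(u)=\inf_r\|u-\psi(\cdot+r)\|_\W$. We call a solution $u\in C(I;\W)$ of \eqref{model} \emph{conservative} if it conserves $E$, $F$ and, in the periodic case, the mean. Smooth solutions are conservative. For the ILW and Smith equations, the Cauchy problem is globally well posed in $\W=H^{1/2}$ on the line and on the circle \cite{MV}, so the next theorem applies to all nearby data and all times.

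\begin{teo}\label{orbital}
There are $\eta,C>0$ such that every conservative solution with $d(u(0))\le\eta$ satisfies $d(u(t))\le C\,d(u(0))$ on its whole interval of existence.
\end{teo}

\begin{proof}
We use the classical Lyapunov argument \cite{Be,Bo,GSS}. For $\Lambda>0$ define
$$
V(u)=E(u)+cF(u)+b\,\widehat u(0)+\Lambda\big[(F(u)-F(\psi))^2+\widehat u(0)^2\big],
$$
where the terms containing $\widehat u(0)$ are omitted on the line. This functional is smooth on $\W$, conserved and translation invariant. We have $V'(\psi)=0$ and
$$
\langle V''(\psi)f,f\rangle=\langle\LL f,f\rangle+2\Lambda\big[\langle f,\psi\rangle^2+\widehat f(0)^2\big].
$$

Let $f$ be orthogonal to $\psi'$. Write $f=f_1+f_2$, where $f_2$ is the orthogonal projection of $f$ onto the span of $\psi$ and, in the periodic case, $1$. By Theorem \ref{spectral}(i),
$$
\langle\LL f,f\rangle\ge\tfrac\nu2\|f_1\|_\W^2-C\|f_2\|_{L^2}^2 .
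$$
So, for large $\Lambda$, $V''(\psi)$ is coercive in $\W$ on the orthogonal complement of $\psi'$.

If $d(u)$ is small, choose $r$ to minimize the $L^2$ norm of $f=u(\cdot+r)-\psi$. Then $f$ is orthogonal to $\psi'$ and $d(u)\le\|f\|_\W\le Cd(u)$. Taylor's formula gives
$$
C^{-1}d(u)^2\le V(u)-V(\psi)\le Cd(u)^2 .
$$
The theorem follows from the conservation of $V$ and the continuity of $t\mapsto d(u(t))$.
\end{proof}

This completes the proofs of Theorems \ref{main1} and \ref{main2}.

\begin{obs}
The ILW waves of \cite{ACN} have Fourier coefficients proportional to $\sinh(pn)/\sinh(qn)$ with $0<p<q$. They are Fourier-monotone, so Theorem \ref{main1} gives their stability for every period, depth and speed.
\end{obs}

\begin{obs}
The lower growth condition in (H) cannot be dropped from the theorems as stated. For $\theta=|\xi|^\alpha$, scaling shows that $\widehat Q_c(0)$ is proportional to $c^{1-1/\alpha}$ and that $\int Q_c^2$ is proportional to $c^{2-1/\alpha}$. So the monotonicity of $\widehat Q_c$ fails for $\alpha<1$, and that of the momentum fails for $\alpha\le1/2$. Theorem \ref{main1} makes no assertion about perturbations whose period differs from that of the wave.
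\end{obs}

\end{document}
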